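\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title{Nonabelian groups of exotic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed smooth $4$-manifold $X$ such that the kernel of
$\pi_0\Diff(X)\to\pi_0\Homeo(X)$ contains a nonabelian free group.
We also construct closed $4$-manifolds with infinite cyclic fundamental group
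for which this kernel has any given finite group as a subquotient.
The diffeomorphisms come from symmetries of a block,
as in the equivariant corks of Auckly--Kim--Melvin--Ruberman and Masuda.
We detect them by the ordinary Seiberg--Witten invariants of twisted cyclic covers.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The difference between the smooth and topological categories in dimension $4$
shows up in the symmetries of a manifold as well as in its smooth structures.
A diffeomorphism is called \emph{exotic} if it is isotopic to the identity
through homeomorphisms but not through diffeomorphisms.
Together with the identity, the isotopy classes of such maps form the group
\[
\E(X):=\ker\bigl(\pi_0\Diff(X)\to\pi_0\Homeo(X)\bigr).
\]
For a closed manifold of any other dimension this group is finite,
by smoothing theory (cf.\ \cite[Essay V]{KS}).

Ruberman found the first exotic diffeomorphisms of closed $4$-manifolds \cite{Rub98}
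and showed that $\E(X)$ can be infinitely generated \cite{Rub99}.
Many further examples are now known (cf.\ \cite{BK,KM,Bar} and the survey \cite{Kon}).
Recent papers treat closed aspherical manifolds \cite{KLMM} and the $4$-sphere \cite{KPT}.
For open manifolds the group can be far from abelian.
Gompf turned the equivariant corks of Auckly--Kim--Melvin--Ruberman \cite{AKMR}
into exotic $\R^4$'s for which $\E$ contains nonabelian free groups \cite{Gom}.
Masuda used wreath products to obtain corks with infinite nonabelian symmetry,
and an exotic $\R^4$ for which $\E$ contains all polycyclic groups \cite{Mas}.

These nonabelian groups are detected at the end of the manifold,
so the argument does not apply to compact manifolds.
There the usual tool is gauge theory for a family over the circle.
It produces homomorphisms from $\E(X)$ to abelian groups, and these vanish on every commutator.
We know of no compact $4$-manifold for which $\E(X)$ has been shown to be nonabelian.
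This paper answers the resulting question:
\emph{do exotic diffeomorphisms of a closed $4$-manifold always commute up to smooth isotopy?}

\begin{thm}
\label{thm:main}
\leavevmode
\begin{enumerate}
\item There is a closed connected oriented smooth $4$-manifold $X$
such that $\E(X)$ contains a free group of rank two.
\item For every $n\ge5$, there is a closed connected oriented smooth $4$-manifold $X_n$
with $\pi_1(X_n)\cong\Z$ such that a subgroup of $\E(X_n)$ maps onto the alternating group $\mathfrak A_n$.
\end{enumerate}
\end{thm}

By (2), the group $\E(X_n)$ is not solvable,
and every finite group is a subquotient of $\E(X_n)$ for large $n$.
The manifold in (1) has fundamental group $F_3\times\Z$, where $F_3$ is free of rank three.
Our method needs $b_1>0$, and we do not settle the simply connected case.

We outline the proof. We borrow the basic construction from \cite{AKMR,Mas}:
attach identical pieces to a \emph{block}, and let the symmetries of the block permute them.
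Our blocks are surfaces, and the pieces are knot exteriors.
For (1) no pieces are needed, and we use mapping classes of the block itself.
In both cases we obtain a group acting on a $3$-manifold $Y$, and hence on $Y\times S^1$.
We then take fiber sums with $K3$ surfaces along tori that the group fixes.
This arranges simply connected generalized corks in a ring around the $S^1$ factor.

Two things must be proved. The first is topological triviality.
It cannot be read off from homotopy theory,
since homotopic homeomorphisms of a non-simply-connected $4$-manifold need not be isotopic
(cf.\ \cite{BG,Cha}).
We factor each diffeomorphism into two homeomorphisms supported in simply connected pieces.
We then show that the obstructions for the factors vanish far enough down the derived series.

The second is smooth nontriviality.
Given a diffeomorphism $\varphi$, we divide the infinite cyclic cover by a lift of $\varphi$
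composed with a large deck transformation.
The quotient is a closed $4$-manifold that depends only on the isotopy class of $\varphi$.
Its Seiberg--Witten invariant is not additive in $\varphi$, so it can detect commutators.

The quotient construction is a form of Siebenmann's twist gluing \cite{Sie}.
The motivation for using it is the description of Seiberg--Witten invariants
as Lefschetz numbers on Floer homology \cite{Fro,LRS}, although no Floer theory enters our proofs.
The quotients are link surgery manifolds of the kind studied in \cite{FS,McT}.
The action of braids on the exterior of a connected sum of knots is described in \cite{Bud}.

Section \ref{sec:pre} collects the results that we quote.
In Section \ref{sec:construct} we construct the diffeomorphisms and prove that they are topologically trivial.
Section \ref{sec:twist} introduces twisted cyclic covers.
In Section \ref{sec:app} we choose two blocks and prove Theorem \ref{thm:main}.

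\section{Preliminaries}
\label{sec:pre}

Manifolds are smooth and oriented, and homeomorphisms and diffeomorphisms preserve orientations.
Corners are rounded without comment.
Homology has integer coefficients unless others are shown.
We write $\nu$ for a tubular neighborhood.
The derived series of a group $G$ is $G^{(0)}=G$, $G^{(k+1)}=[G^{(k)},G^{(k)}]$.
A surjection $G\to G'$ maps $G^{(k)}$ onto $G'^{(k)}$.

\subsection{Homologically solvable actions}

\begin{defn}
An action of a group $G$ on a compact manifold $M$ by homeomorphisms is
\emph{homologically solvable} if $G^{(k)}$ acts trivially on $H_*(M)$ for some $k$.
\end{defn}

\begin{lem}
\label{lem:mv}
Let $G$ act on $M=M_1\cup M_2$, where $M_1$ and $M_2$ are invariant codimension zero submanifolds
meeting along a hypersurface $M_0$.
Suppose that the action on $M_0$ is homologically solvable.
Then the action on $M$ is homologically solvable if and only if the actions on $M_1$ and $M_2$ are.
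\end{lem}

\begin{proof}
Let $A\to B\to C$ be an exact sequence of $G$-modules, and suppose that $G^{(k)}$ acts trivially on $A$ and $C$.
For $g\in G^{(k)}$, the endomorphism $g-1$ of $B$ takes values in the image of $A$ and vanishes on that image.
Any two such elements $g$ therefore commute on $B$, so $G^{(k+1)}$ acts trivially on $B$.
Apply this to the Mayer--Vietoris sequence.
\end{proof}

\subsection{Homeomorphisms of simply connected $4$-manifolds}

The following is the special case of Boyer's realization theorem in which the isometry of $H_2$ is the identity.
The hypothesis on the spin structure says that $V\cup_g-V$ is spin, which makes his obstruction vanish.

\begin{thm}[Boyer {\cite[Theorem 0.7 and Proposition 0.8]{Boy}}]
\label{thm:boyer}
Let $V$ be a compact simply connected spin $4$-manifold with nonempty connected boundary.
Let $g$ be a diffeomorphism of $\partial V$ that acts trivially on $H_*(\partial V)$
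and preserves the spin structure induced from $V$.
Then $g$ extends to a homeomorphism of $V$ that acts trivially on $H_2(V)$.
\end{thm}

If a homeomorphism $F$ of $W$ fixes $\partial W$ pointwise, its \emph{variation} is the map
\[
H_2(W,\partial W)\to H_2(W),\qquad [z]\mapsto[z-F(z)].
\]
The next theorem builds on \cite{Per,Qui,GGHKP}.

\begin{thm}[Orson--Powell {\cite[Theorem A]{OP}}]
\label{thm:op}
Let $W$ be a compact simply connected $4$-manifold with nonempty connected boundary.
A homeomorphism of $W$ that fixes $\partial W$ pointwise and has zero variation
is topologically isotopic to the identity rel boundary.
\end{thm}

\begin{cor}
\label{cor:two}
Let $W$ be as in Theorem \ref{thm:op}.
Let $\rho_1,\rho_2$ be actions of a group $G$ on $W$ by homeomorphisms that agree on $\partial W$.
Suppose that they are homologically solvable on $W$ and on $\partial W$.
Then there is $k$ such that $\rho_1(g)\rho_2(g)^{-1}$ is topologically isotopic to the identity
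rel boundary for all $g\in G^{(k)}$.
\end{cor}

\begin{proof}
Both $\rho_1\cup\rho_2$ and $\rho_2\cup\rho_2$ are actions on the double $DW=W\cup-W$.
By Lemma \ref{lem:mv}, some $G^{(k)}$ acts trivially on $H_2(DW)$ under both.
Let $g\in G^{(k)}$ and $F:=\rho_1(g)\rho_2(g)^{-1}$.
Then $F\cup\id$ acts trivially on $H_2(DW)$.
Applying it to the double of a relative cycle $z$, we see that $z-F(z)$ is null-homologous in $DW$.
Since $W$ is a retract of $DW$, the variation of $F$ is zero, and Theorem \ref{thm:op} applies.
\end{proof}

\subsection{Seiberg--Witten invariants}

Put $H(X):=H_2(X)/\text{torsion}$, and write $e^x\in\Z[H(X)]$ for the monomial given by $x\in H(X)$.
For a closed $4$-manifold $X$ with $b^+>1$, the Seiberg--Witten polynomial is
\[
\SW_X:=\sum_{\mathfrak s}\mathrm{SW}_X(\mathfrak s)\,e^{\mathrm{PD}(c_1(\mathfrak s))}\in\Z[H(X)].
\]
It is preserved by diffeomorphisms up to sign.
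Below, $F$ denotes a regular fiber of an elliptic $K3$ surface with a section.
Recall that $K3-\nu F$ is simply connected and has $b^+=2$.

\begin{thm}[Taubes {\cite[Theorem 1.1]{Tau}}, Meng--Taubes \cite{MT}]
\label{thm:product}
Let $X$ be a closed $4$-manifold with $b^+>1$, cut into pieces along disjoint $3$-tori.
Suppose that some class in $H^2(X;\R)$ restricts nontrivially to each of the $3$-tori.
Then $\SW_X$ is, up to sign, the product of the images of the relative invariants of the pieces.
Up to units, the relative invariants that we need are the following.
\begin{enumerate}
\item[(a)] For $K3-\nu F$, it is $e^{[F]}-e^{-[F]}$.
\item[(b)] Let $M$ be a compact $3$-manifold bounded by tori, with $b_1(M)>1$.
For $S^1\times M$, it is the multivariable Alexander polynomial $\Delta_M$,
with each $x\in H_1(M)/\mathrm{torsion}$ replaced by $e^{2[S^1\times x]}$.
\item[(c)] In particular, let $S$ be a compact surface with nonempty boundary and $\chi(S)<0$.
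For $S\times T^2$, it is $(e^{[T^2]}-e^{-[T^2]})^{-\chi(S)}$.
\end{enumerate}
\end{thm}

Let $E(J)$ be the exterior of a knot $J\subset S^3$.
\emph{Knot surgery} on a torus $T\subset X$ replaces $\nu T=T\times D^2$ by $S^1\times E(J)$,
so that the longitude of $J$ is glued to $\partial D^2$.
The homology of the result $X_J$ is naturally identified with that of $X$.
Fintushel and Stern computed its invariant \cite{FS}.
The version without hypotheses on fundamental groups follows from \cite{Tau,MT}.

\begin{thm}
\label{thm:knot}
If $b^+(X)>1$ and $[T]\ne0$ in $H_2(X;\R)$, then $\SW_{X_J}=\pm\SW_X\cdot\Delta_J(e^{2[T]})$.
\end{thm}

To compare polynomials without choosing a basis, we use the logarithmic Mahler measure
(cf.\ \cite{SilW} for its use with Alexander polynomials).
For a finitely generated free abelian group $H$ and $p\in\Z[H]$, it is
\[
m(p):=\int_{\mathrm{Hom}(H,U(1))}\log|p(\xi)|\,d\xi ,
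\]
where $d\xi$ is the Haar probability measure and $m(0)=-\infty$.
We have $m(pp')=m(p)+m(p')$.
Units have measure zero, and so does $e^x-e^{-x}$ for $x\ne0$.
An injective homomorphism $H\to H'$ does not change the measure, because its dual is surjective.
Hence
\[
\mm(X):=m(\SW_X)
\]
is a diffeomorphism invariant of closed $4$-manifolds with $b^+>1$.

\section{Constructing topologically trivial diffeomorphisms}
\label{sec:construct}

The following is a two-dimensional counterpart of the blocks in \cite[Section 4]{Mas}.

\begin{defn}
A \emph{block} $\Phi$ consists of the following data.
\begin{itemize}
\item A closed connected surface $\Sigma$ and a compact connected subsurface $P$ with $\partial P\neq\emptyset$.
\item Simple closed curves $\gamma_1,\dots,\gamma_l$ in the interior of $P$, with $l\ge1$,
and annular neighborhoods $A_1,\dots,A_l$ of them.
The curves may meet each other.
They must normally generate $\pi_1(P)$, form a basis of $H_1(P)$,
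and be linearly independent in $H_1(\Sigma;\R)$.
\item Disjoint orientation-preserving embeddings $d_1,\dots,d_n$ of $D^2$ in the interior of $P$
that miss the annuli. We allow $n=0$.
\end{itemize}
A \emph{diffeomorphism of $\Phi$} is a diffeomorphism $h$ of $\Sigma$
that is supported in the interior of $P$, fixes the annuli pointwise,
and satisfies $h\circ d_j=d_{\widehat h(j)}$ for a permutation $\widehat h\in\mathfrak S_n$.
\end{defn}

We associate a closed $4$-manifold to a block.
Let $J$ be the figure-eight knot, and write $S^1_\mu$ for a circle with homology class $\mu$.
In $\Sigma\times S^1_\mu$, replace each solid torus $d_j(D^2)\times S^1_\mu$ by a copy of $E(J)$.
We use the same gluing map for all $j$.
It sends the meridian of $J$ to $S^1_\mu$ and the longitude to $d_j(\partial D^2)$.
Call the resulting closed $3$-manifold $Y$, and let $N\subset Y$ be the part lying over $P$.

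Each $E(J)$ has the homology of the solid torus that it replaces.
So $H_1(N)$ has the basis $\mu,\gamma_1,\dots,\gamma_l$,
and $H_2(N)$ is generated by the tori $\gamma_i\times S^1_\mu$.
Since a knot group is normally generated by a meridian,
$\pi_1(N)$ is normally generated by $\mu,\gamma_1,\dots,\gamma_l$.

Choose distinct numbers $s_1,\dots,s_l\in(0,1)$.
In $Y\times\R/2\Z$, consider the $2l$ disjoint tori
\[
\gamma_i\times S^1_\mu\times\{s_i\},\qquad \gamma_i\times S^1_\mu\times\{s_i+1\}\qquad(1\le i\le l).
\]
Their neighborhoods are products of $A_i\times S^1_\mu$ with short intervals,
and this identifies each with $T^2\times D^2$.
Let $X=X(\Phi)$ be the fiber sum of $Y\times\R/2\Z$ with a $K3$ surface along each of these tori.
In these coordinates we use the same gluing map for all of them.
By van Kampen's theorem,
\begin{equation}
\label{eq:pi1}
\pi_1(X)\cong\bigl(\pi_1(\Sigma)/\langle\!\langle\gamma_1,\dots,\gamma_l\rangle\!\rangle\bigr)\times\Z .
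\end{equation}

A diffeomorphism $h$ of $\Phi$ induces a diffeomorphism $f_h$ of $Y$.
It is $h\times\id$ outside the knot exteriors,
and it carries the $j$-th copy of $E(J)$ identically to the $\widehat h(j)$-th copy.
The map $f_h\times\id$ is the identity on the neighborhoods of the $2l$ tori.
We extend it by the identity over the $K3$ pieces to get $\varphi_h\in\Diff(X)$.
The assignment $h\mapsto\varphi_h$ is a homomorphism.

\begin{thm}
\label{thm:top}
Let a group $G$ act on $\Sigma$ by diffeomorphisms of a block $\Phi$.
Then there is $k\ge1$ such that $\varphi_h$ is topologically isotopic to the identity of $X(\Phi)$
for every $h\in G^{(k)}$.
\end{thm}

Let $V$ and $V'$ be the manifolds obtained from $N\times[0,1]$ and $N\times[1,2]$
by performing the fiber sums that lie in them.
They are diffeomorphic, and their boundaries are doubles of $N$, which are connected.

\begin{lem}
\label{lem:V}
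The manifold $V$ is simply connected and spin.
The action $\varphi$ of $G$ on $V$ is homologically solvable.
The same holds for $V'$.
\end{lem}

\begin{proof}
Since $K3-\nu F$ is simply connected, the sums kill the meridians of the tori
and the loops $\mu,\gamma_1,\dots,\gamma_l$. Thus $\pi_1(V)=1$.

The classes $\mu,\gamma_1,\dots,\gamma_l$ are independent in $H_1(N;\Z/2)$.
We may therefore prescribe a spin structure on $N\times[0,1]$ freely on these framed loops.
The spin structure of $K3$ imposes one condition on each $\gamma_i$ and one on $\mu$.
The condition on $\mu$ is the same for all $i$, because the gluing maps are the same.
So all conditions can be met, and $V$ is spin.

The group $G$ fixes representatives of generators of $H_*(N)$,
so it acts trivially on $H_*(N\times[0,1])$.
It fixes the neighborhoods of the tori and the $K3$ pieces pointwise.
Now apply Lemma \ref{lem:mv} twice,
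first to remove the neighborhoods and then to insert the $K3$ pieces.
\end{proof}

For $h\in G$, let $g_h$ be the diffeomorphism of $\partial V$
that is $f_h$ on $N\times\{0\}$ and the identity elsewhere.
Let $g'_h$ be the diffeomorphism of $\partial V'$ that is $f_h$ on $N\times\{2\}$ and the identity elsewhere.

\begin{lem}
\label{lem:extend}
There is $j$ such that, for all $h\in G^{(j)}$, the maps $g_h$ and $g'_h$
extend to homeomorphisms of $V$ and $V'$ that act trivially on homology.
\end{lem}

\begin{proof}
By Lemma \ref{lem:mv}, some $G^{(i)}$ acts trivially on $H_*(\partial V)$ through the maps $g_h$.
It then acts by translations on the set of spin structures of $\partial V$,
which is an affine space over $H^1(\partial V;\Z/2)$.
So $G^{(i+1)}$ fixes every spin structure, and Theorem \ref{thm:boyer} applies.
The only reduced homology of $V$ is $H_2(V)$,
because $V$ is simply connected with connected boundary.
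The argument for $V'$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Let $j$ be as in Lemma \ref{lem:extend}, and let $\mathbb F$ be the free group on the set $G^{(j)}$.
Write $w\mapsto\bar w$ for the natural surjection $\mathbb F\to G^{(j)}$.
For each free generator, choose extensions as in Lemma \ref{lem:extend}.
These choices define homologically trivial actions of $\mathbb F$ on $V$ and $V'$,
whose restrictions to the boundaries are $g_{\bar w}$ and $g'_{\bar w}$.

The two actions fit together in $X$.
Both are trivial on $N\times\{1\}$, and both are $f_{\bar w}$ on $N\times\{0\}=N\times\{2\}$.
They are also trivial on $\partial N\times\R/2\Z$.
Extending by the identity, we obtain an action $\psi$ of $\mathbb F$ on $X$ by homeomorphisms.

There are two ways of cutting $V\cup V'\subset X$ open:
\[
W:=V\cup_{N\times\{1\}}V',\qquad W':=V'\cup_{N\times\{2\}=N\times\{0\}}V .
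\]
Both manifolds are simply connected and have connected boundary.
Their interiors embed in $X$.
Hence an isotopy of either one rel boundary extends by the identity to an isotopy of $X$.

On $W$, the actions $w\mapsto\varphi_{\bar w}$ and $\psi$ agree along the boundary.
They are homologically solvable on $W$ and $\partial W$, by Lemmas \ref{lem:mv} and \ref{lem:V}.
Corollary \ref{cor:two} shows that $\varphi_{\bar w}\psi(w)^{-1}$
is topologically isotopic to the identity of $X$ for all $w$ in some term of the derived series of $\mathbb F$.

On $W'$, the action $\psi$ fixes the boundary pointwise,
and it is homologically solvable by Lemma \ref{lem:mv}.
Apply Corollary \ref{cor:two} to $\psi$ and the trivial action.
It shows that $\psi(w)$ is topologically isotopic to the identity of $X$
for all $w$ in some term of the derived series.

Choose $i\ge1$ such that both conclusions hold on $\mathbb F^{(i)}$.
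Then $\varphi_{\bar w}$ is topologically isotopic to the identity for all $w\in\mathbb F^{(i)}$.
Since $\mathbb F^{(i)}$ maps onto $G^{(i+j)}$, we may take $k=i+j$.
\end{proof}

\section{Constructing twisted cyclic covers}
\label{sec:twist}

Let $X$ be any closed connected manifold, and let $\widetilde X\to X$ be a connected infinite cyclic cover
whose deck group is generated by $\tau$.
Choose a proper function $u\colon\widetilde X\to\R$ with $u\circ\tau=u+1$.
Suppose that $\varphi\in\Diff(X)$ has a lift $\widetilde\varphi$ that commutes with $\tau$.
The function $u\circ\widetilde\varphi-u$ is $\tau$-invariant, hence bounded.
For large $q$, the map $\tau^q\widetilde\varphi$ therefore increases $u$ by an amount
between $1$ and a constant.
So it generates a free, properly discontinuous and cocompact action of $\Z$.
We call the closed manifold
\[
X[\widetilde\varphi,q]:=\widetilde X/\langle\tau^q\widetilde\varphi\rangle
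\]
a \emph{twisted cyclic cover}.
Note that $X[\id,q]$ is the usual $q$-fold cyclic cover of $X$.

\begin{prop}
\label{prop:isotopy}
If $\varphi$ is smoothly isotopic to the identity, then there is an integer $j$ such that
$X[\widetilde\varphi,q]$ is diffeomorphic to $X[\id,q+j]$ for all large $q$.
\end{prop}

\begin{proof}
Lift an isotopy to a family $\widetilde\varphi_r$, $r\in[0,1]$, with $\widetilde\varphi_1=\widetilde\varphi$.
Then $\widetilde\varphi_0=\tau^j$ for some $j$, and every $\widetilde\varphi_r$ commutes with $\tau$.
The functions $u\circ\widetilde\varphi_r-u$ are bounded uniformly in $r$.
For large $q$, the map
\[
(x,r)\longmapsto(\tau^q\widetilde\varphi_r(x),r)
\]
therefore generates a free, properly discontinuous and cocompact action on $\widetilde X\times[0,1]$.
The projection of the quotient to $[0,1]$ is a proper submersion.
By Ehresmann's theorem its fibers over $0$ and $1$ are diffeomorphic.
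\end{proof}

We now return to $X=X(\Phi)$.
Let $\widetilde X$ be the cover obtained from $Y\times\R$ by fiber sums
along all the tori $\gamma_i\times S^1_\mu\times\{s\}$ with $s\in s_i+\Z$.
The deck transformation $\tau$ is translation by $2$.
The diffeomorphism $\varphi_h$ has the lift $\widetilde\varphi_h$ given by $f_h\times\id$.
We abbreviate $X[\widetilde\varphi_h,q]$ to $X(h,q)$.

To describe this manifold, let
\[
M_h:=\Sigma\times\R\,/\,(y,s)\sim(h(y),s+2q)
\]
be the mapping torus of $h$.
It contains the link $L$ formed by the $2lq$ curves $\gamma_i\times\{s\}$ with $s\in s_i+\Z$.
Let $Z(h,q)$ be the fiber sum of $S^1_\mu\times M_h$ with $K3$ surfaces
along the components of $S^1_\mu\times L$.
It contains $K3-\nu F$, so it has $b^+>1$.

\begin{lem}
\label{lem:describe}
The manifold $X(h,q)$ is obtained from $Z(h,q)$ by one knot surgery with $J$
for each cycle of the permutation $\widehat h$, fixed points included.
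The surgery torus is $S^1_\mu\times K$,
where $K\subset M_h$ is the loop traced by the centers of the discs in that cycle.
\end{lem}

\begin{proof}
By definition, $X(h,q)$ is the mapping torus of $f_h$ with the $2lq$ fiber sums performed.
The first return map of $f_h$ on each copy of $E(J)$ is the identity.
So the copies belonging to one cycle sweep out a single $S^1\times E(J)$.
It takes the place of $S^1_\mu\times\nu K$,
and the longitude of $J$ is glued to the meridian of $K$.
\end{proof}

The next lemma verifies the homological hypotheses of Theorems \ref{thm:product} and \ref{thm:knot}.

\begin{lem}
\label{lem:classes}
For every $a\in H^1(M_h;\R)$ there is $\bar a\in H^2(Z(h,q);\R)$ such that
\[
\langle\bar a,[S^1_\mu\times x]\rangle=a(x)\qquad\text{for all }x\in H_1(M_h-\nu L).
\]
In particular, $[S^1_\mu\times x]\neq0$ in $H_2(Z(h,q);\R)$ whenever $x\ne0$ in $H_1(M_h;\R)$.
\end{lem}

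\begin{proof}
Consider the product of $a$ with the generator of $H^1(S^1_\mu)$.
Its restriction to the neighborhood $T^2\times D^2$ of a summing torus is determined by its value on $T^2$.
Since $[F]\ne0$, some class in $H^2(K3;\R)$ takes the same value on $F$.
The two classes agree on the $3$-torus along which we glue.
By the Mayer--Vietoris sequence, they are restrictions of a class on $Z(h,q)$.
\end{proof}

\section{Applications to groups of exotic diffeomorphisms}
\label{sec:app}

\subsection{A free group}

Let $P$ be a disc with three holes, and let $\Sigma$ be its double, which has genus three.
Let $\gamma_1,\gamma_2,\gamma_3$ be parallel to the boundaries of the holes,
with disjoint annular neighborhoods $A_i$, and take $n=0$.
This is a block $\Phi$, and $\pi_1(X(\Phi))\cong F_3\times\Z$ by \eqref{eq:pi1}.

The surface $\Sigma$ is the union of the three annuli and two four-holed spheres $P_0$ and $P_1$.
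Here $P_0\subset P$ is bounded by the outer boundary of $P$ and one boundary circle of each annulus.
Choose essential nonperipheral simple closed curves $c,d$ in $P_0$ that meet minimally in two points.
Let $G$ be the free group on $t_c,t_d$, acting on $\Sigma$ by Dehn twists about $c$ and $d$.
It acts by diffeomorphisms of $\Phi$.
On $H_1(\Sigma)$ the two twists act by transvections along classes with intersection number zero.
These commute, so $G^{(1)}$ acts trivially on $H_1(\Sigma)$.

For $h\in G$, let $Q_h\subset M_h$ be the mapping torus of $h|_{P_0}$.
Since $h$ acts trivially on $H_1(P_0)$, we have $H_1(Q_h)=H_1(P_0)\oplus\Z\cong\Z^4$.
The second summand is generated by the loop traced by a point of $\partial P_0$.

\begin{lem}
\label{lem:alex}
For all $h\in G^{(1)}$ and all $q$, we have $\mm(X(h,q))=m(\Delta_{Q_h})$.
\end{lem}

\begin{proof}
Since $n=0$, we have $X(h,q)=Z(h,q)$.
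Cut this manifold along the $3$-tori lying over $\partial P_0\cup\partial P_1$
and along the boundaries of the $K3$ pieces. The pieces are:
\begin{itemize}
\item $S^1_\mu\times Q_h$;
\item $P_1\times T^2$, where $T^2$ is the product of $S^1_\mu$ and the circle direction of $M_h$;
\item for each $i$, the product of $S^1_\mu\times\gamma_i$ and an annulus with $2q$ holes;
\item copies of $K3-\nu F$, in each of which $F$ is parallel to some $S^1_\mu\times\gamma_i$.
\end{itemize}

Since $h$ acts trivially on $H_1(\Sigma)$, we have $H_1(M_h)\cong H_1(\Sigma)\oplus\Z$.
Thus $H_1(Q_h)$ injects into $H_1(M_h;\R)$.
Each cutting $3$-torus contains a torus $S^1_\mu\times x$ with $x\neq0$ in $H_1(M_h;\R)$.
Lemma \ref{lem:classes}, applied to a generic $a$, gives a class that is nontrivial on all of them.
So Theorem \ref{thm:product} applies.

Every piece other than the first contributes a power of some $e^y-e^{-y}$.
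By Lemma \ref{lem:classes} we have $y\ne0$, so these factors have measure zero.
The first piece contributes the image of $\Delta_{Q_h}$ under $x\mapsto2[S^1_\mu\times x]$.
This map is injective by Lemma \ref{lem:classes}, so it preserves the measure.
\end{proof}

\begin{lem}
\label{lem:positive}
We have $m(\Delta_{Q_1})=0$, and $m(\Delta_{Q_h})>0$ for every $h\in G^{(1)}\setminus\{1\}$.
\end{lem}

\begin{proof}
Write a character of $H_1(Q_h)$ as $(\xi,t)$,
where $\xi$ is a character of $H_1(P_0)$ and $t\in U(1)$.
If $\xi$ is nontrivial, then the homology of $P_0$ with coefficients twisted by $\xi$
is two-dimensional and lies in degree one.
Let $h_\xi$ be the automorphism of $H_1(P_0;\mathbb C_\xi)$ induced by $h$.

Since $b_1(Q_h)>1$, the Alexander polynomial of $Q_h$ is its Milnor torsion \cite{Tur}.
The formula for the torsion of a mapping torus \cite{Mil} gives
\[
|\Delta_{Q_h}(\xi,t)|=|\det(1-t\,h_\xi)|\qquad(\xi\ne1).
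\]
Let $\lambda_1(\xi),\lambda_2(\xi)$ be the eigenvalues of $h_\xi$.
Integrating over $t$ by Jensen's formula, we obtain
\begin{equation}
\label{eq:jensen}
m(\Delta_{Q_h})=\int\sum_{i=1}^2\max\{0,\log|\lambda_i(\xi)|\}\,d\xi .
\end{equation}
This vanishes for $h=1$.
In general the integrand is nonnegative, and it is continuous for $\xi\ne1$.
It is therefore enough to find one $\xi\neq1$ at which it is positive.

Let $\xi_0$ take the value $-1$ on all four boundary circles of $P_0$.
The associated double cover of $P_0$ is a torus with four holes.
The space $H_1(P_0;\mathbb C_{\xi_0})$ is the $(-1)$-eigenspace of the deck involution on its first homology,
and this eigenspace is identified with $H_1(T^2;\mathbb C)$ by filling the holes.
Each of $c$ and $d$ lifts to two parallel curves in $T^2$,
and a lift of $c$ meets a lift of $d$ once.
Hence, up to sign and in a suitable basis, the generators of $G$ act by
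\[
t_c\longmapsto\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
t_d\longmapsto\begin{pmatrix}1&0\\-2&1\end{pmatrix}.
\]
These matrices freely generate the level two congruence subgroup of $\mathrm{PSL}_2(\Z)$,
which uniformizes the thrice-punctured sphere.
This subgroup has no elliptic elements.
Its parabolic elements are the conjugates of the nonzero powers of $t_c$, $t_d$ and $t_ct_d$,
and none of these lies in $G^{(1)}$.
So every $h\in G^{(1)}\setminus\{1\}$ is hyperbolic,
and $h_{\xi_0}$ has an eigenvalue of modulus greater than one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Let $X=X(\Phi)$, and let $k\geq1$ be given by Theorem \ref{thm:top}.
Then $h\mapsto[\varphi_h]$ is a homomorphism $G^{(k)}\to\E(X)$.
Suppose that $h$ lies in its kernel.
By Proposition \ref{prop:isotopy}, $X(h,q)$ is diffeomorphic to $X(1,q')$ for some $q$ and $q'$.
Lemma \ref{lem:alex} gives $m(\Delta_{Q_h})=m(\Delta_{Q_1})$,
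and Lemma \ref{lem:positive} gives $h=1$.
Thus $G^{(k)}$ embeds in $\E(X)$.
It is a nontrivial normal subgroup of a free group of rank two, so it is a nonabelian free group.
\end{proof}

\subsection{Alternating groups}

Fix $n\ge5$. Let $\Sigma=T^2$, let $\gamma_1,\gamma_2$ be its two standard curves,
and let $P$ be the complement of an open disc that misses their annular neighborhoods.
Choose a disc $B$ in the interior of $P$ that also misses the annuli,
and place $d_1,\dots,d_n$ in the interior of $B$.
This is a block $\Phi_n$.
Put $X_n:=X(\Phi_n)$. By \eqref{eq:pi1}, $\pi_1(X_n)\cong\Z$.

Let $G$ be the group of all diffeomorphisms of $\Phi_n$ that are supported in the interior of $B$.
Half twists show that $h\mapsto\widehat h$ maps $G$ onto $\mathfrak S_n$.
Let $c(h)$ be the number of cycles of $\widehat h$, fixed points included.

\begin{lem}
\label{lem:cycles}
For all $h\in G$ and all $q$, we have
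\[
\mm(X_n(h,q))=c(h)\log\frac{3+\sqrt5}{2}.
\]
\end{lem}

\begin{proof}
We first compute $\mm(Z(1,q))$.
Cut $Z(1,q)$ along the boundaries of the $K3$ pieces,
and along one $3$-torus $S^1_\mu\times\Sigma\times\{s\}$ between each two consecutive components of $L$.
Each piece is either $K3-\nu F$ or the product of a pair of pants with some $S^1_\mu\times\gamma_i$.
Every cutting $3$-torus contains a parallel copy of some $S^1_\mu\times\gamma_i$.
By Lemma \ref{lem:classes} and Theorem \ref{thm:product},
$\SW_{Z(1,q)}$ is a unit times a product of factors $e^y-e^{-y}$ with $y\ne0$.
Hence $\mm(Z(1,q))=0$.

If we disregard the discs $d_j$, then $h$ is isotopic to the identity by an isotopy supported in $B$.
So $Z(h,q)$ is diffeomorphic to $Z(1,q)$, and $\mm(Z(h,q))=0$.

By Lemma \ref{lem:describe}, $X_n(h,q)$ is obtained from $Z(h,q)$ by $c(h)$ knot surgeries
on disjoint tori $S^1_\mu\times K$.
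Each loop $K$ has positive degree over the base circle of $M_h$.
By Lemma \ref{lem:classes}, each torus is therefore nonzero in real homology.
By Theorem \ref{thm:knot}, each surgery adds $m(\Delta_J)$ to the measure.
Finally, $\Delta_J(t)=-t+3-t^{-1}$ has measure $\log\frac{3+\sqrt5}2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Let $k\ge1$ be given by Theorem \ref{thm:top},
and let $\Gamma\subset\E(X_n)$ be the image of $G^{(k)}$ under $h\mapsto[\varphi_h]$.
Suppose that $\varphi_h$ is smoothly isotopic to the identity.
Proposition \ref{prop:isotopy} and Lemma \ref{lem:cycles} give $c(h)=c(1)=n$, so $\widehat h=1$.
Therefore $[\varphi_h]\mapsto\widehat h$ is a well-defined homomorphism $\Gamma\to\mathfrak S_n$.
Its image is $\mathfrak S_n^{(k)}$, which equals $\mathfrak A_n$ because $n\ge5$ and $k\ge1$.
\end{proof}

\begin{rem}
The manifold $X(h,q)$ is obtained from $X(1,q)$ by removing one copy of $V$
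and regluing it by $g_h^{\pm1}$.
So whenever $\mm(X(h,q))\neq\mm(X(1,q))$, the map $g_h$ does not extend smoothly over $V$.
For the elements $h$ used above, it does extend as a homeomorphism, by Lemma \ref{lem:extend}.
In this sense $V$ is a generalized cork,
and $\varphi_h$ performs the cork twist on every cross-section of $X$ at once.
\end{rem}

\begin{que}
Is there a closed simply connected $4$-manifold $X$ for which $\E(X)$ is nonabelian?
\end{que}

\begin{que}
Can $\E(X)$ contain a nonabelian free group when $X$ is closed and $\pi_1(X)\cong\Z$?
\end{que}

\end{document}
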